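\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for the KdV-KdV Boussinesq system]{Finite time blow-up of small amplitude solutions to the two-dimensional KdV-KdV Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional ``KdV-KdV'' Boussinesq system for surface waves has smooth solutions of finite energy which blow up in finite time, and that a small amplitude does not prevent this. For every value of the long wave parameter, every $k$ and every $p>2$, blow-up occurs for irrotational Schwartz data of arbitrarily small $W^{k,p}$ norm. The singularity is self-similar. Moreover, for these norms, the data which blow up are dense among smooth irrotational data.
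\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}

Long gravity waves of small amplitude over a flat bottom are modeled by the {\it abcd} Boussinesq systems \cite{BCS1,BCL}
\begin{equation}\label{abcd}
\left\{\begin{array}{l}
\eta_t+\nabla\cdot\bv+\epsilon[\nabla\cdot(\eta\bv)+a\nabla\cdot\Delta\bv-b\Delta\eta_t]=0,\\
\bv_t+\nabla\eta+\epsilon[\frac12\nabla|\bv|^2+c\nabla\Delta\eta-d\Delta\bv_t]=0.
\end{array}\right.
\end{equation}
The unknowns are the elevation $\eta$ of the surface and a horizontal velocity $\bv$. The parameter $\epsilon$ measures both the nonlinear and the dispersive effects, and $a+b+c+d=\frac13$. A basic question is whether the dispersion removes the singularities of the shallow water equations, at least for waves of small amplitude.

Most of the theory provides {\it lower} bounds for the lifespan. For most of the linearly well-posed systems, the time scale $1/\epsilon$ was reached in \cite{SX1,Bu,SWX}. The {\it KdV-KdV} system, $b=d=0$, $a=c=\frac16$, has the strongest dispersion and needs other methods. In two dimensions, Linares, Pilod and Saut \cite{LPS} solved it for irrotational data in $H^s$, $s>\frac32$, up to times of order $\epsilon^{-1/2}$. Saut and Xu \cite{SX2} obtained $\epsilon^{-2/3}$ for smoother data.

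Global existence is known for one system which has an entropy in dimension one \cite{Sc,A}, and for small data when the Hamiltonian is coercive, see \cite{BCS2,KM}. It was doubted in \cite{LPS} that the whole family could be globally well-posed. Singularities have since been observed numerically for some of its members \cite{BC,GKSS}, and a scenario for their formation is studied in \cite{BG}. We know of no earlier proof of blow-up for the two-dimensional KdV-KdV system, even for large data.

Our aim is to show that this system is not globally well-posed, in a strong sense. There are Schwartz data which blow up in finite time although they are as small as one likes in $L^p$, $2<p\le\infty$, together with any given number of derivatives. Every smooth irrotational datum can be approximated in these norms by data which blow up. Data bounded in $W^{1,\infty}$ uniformly in $\epsilon$ can blow up on the Boussinesq time scale $1/\epsilon$. The $L^2$ norm of our data is finite but not small. The mechanism is nonlinear: in contrast with the dispersive blow-up of \cite{BS}, the linear evolution of these data is smooth for all times.

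The proof has three parts. We first construct self-similar solutions of the scale invariant part of the system, which describe the collapse of a drop. We glue an explicit polynomial solution to the state of rest through a thin layer. As for the supercritical heat equation \cite{CRS}, the matching of a fast phase gives infinitely many profiles.

These solutions are large, and the main point is to reach them from small amplitudes. We send in short waves from far away. When they cross a bounded region, their mean stress acts on the longer waves as an external force. We show that such forces steer the solution from rest to any state, up to a small error and up to the short waves themselves, which then leave. The use of fast oscillations to create a force comes from control theory \cite{AS} and convex integration \cite{DS}. Here the equation is not forced, and the control is contained in the initial datum. To make the short waves harmless we spread them over many lacunary frequencies, an idea of Bourgain and Pavlovi\'c \cite{BP}.

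Finally, the collapse has only finitely many unstable directions, and we remove them by a topological argument in the spirit of \cite{BK,MRRS}.

\subsection{Organization of the paper}

Section 2 states the results and reduces the system to one complex equation. The profiles are constructed in Section 3. Section 4 contains the dispersive estimates, and Section 5 the steering by short waves. The blow-up is proved in Section 6.

\subsection{Notations}

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. We set $\langle t\rangle=(1+|t|^2)^{1/2}$, $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $H^\infty=\bigcap_sH^s(\R^2)$. The multiplier with symbol $f(\xi)$ is $f(D)$. The vector of Riesz transforms $\bR=\nabla|D|^{-1}$ preserves real functions. The sharp projections on $\{|\xi|\le2\}$ and on $\{N<|\xi|\le2N\}$, $N=2,4,\dots$, are $P_1$ and $P_N$. A vector field is called radial if it has the form $V(|x|)x/|x|$.

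\section{The KdV-KdV Boussinesq system}

With the normalization of \cite{LPS}, the system is
\begin{equation}\label{KdV}
\left\{\begin{array}{l}
\eta_t+(1+\epsilon\Delta)\nabla\cdot\bv+\epsilon\nabla\cdot(\eta\bv)=0,\\
\bv_t+(1+\epsilon\Delta)\nabla\eta+\frac\epsilon2\nabla|\bv|^2=0,
\end{array}\right.\qquad x\in\R^2,\quad\curl\bv=0.
\end{equation}
We will work with the family
\begin{equation}\label{kappa}
\eta_t+\nabla\cdot\big((\kappa+\Delta)\bv+\eta\bv\big)=0,\qquad
\bv_t+\nabla\big((\kappa+\Delta)\eta+\tfrac12|\bv|^2\big)=0,
\end{equation}
where $\kappa\ge0$. All the positive values of $\kappa$ are equivalent to \eqref{KdV} by scaling. The value $\kappa=0$ governs the small scales.

\begin{theorem}\label{profiles}
There are infinitely many radial pairs $(\eta_*,\bv_*)\in H^\infty$, with $\eta_*\in L^1$, $\int\eta_*>0$ and $\eta_*(0)>0$, such that
\begin{equation}\label{ansatz}
\ell^{-2}(\eta_*,\bv_*)(x/\ell),\qquad\ell=(-3t)^{1/3},\quad t<0,
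\end{equation}
solves \eqref{kappa} with $\kappa=0$.
\end{theorem}

We fix one of these profiles. Our main result is the following.

\begin{theorem}\label{main}
Let $k\ge0$ be an integer and $2<p\le\infty$. There is $C>0$ with the following property. For all $\epsilon,\delta\in(0,1]$ there are Schwartz data with
\[
\curl\bv_0=0,\qquad\|(\eta_0,\bv_0)\|_{W^{k,p}}\le\delta,
\]
for which the solution $(\eta,\bv)\in C([0,T^*);H^\infty)$ of \eqref{KdV} blows up at a time
\[
T^*\le C\big(\delta^{-1}\epsilon^{-\frac{k+1}2}\big)^{\frac1{1-2/p}}.
\]
More precisely, with $\ell(t)=(3\epsilon(T^*-t))^{1/3}$,
\begin{equation}\label{conv}
\ell(t)^2(\eta,\bv)(t,\ell(t)\,\cdot)\longrightarrow(\eta_*,\bv_*)\quad\text{as }t\to T^*,\text{ in every }H^s.
\end{equation}
\end{theorem}

\begin{theorem}\label{dense}
Let $0<\epsilon\le1$, and let $(\eta_0,\bv_0)\in H^\infty$ be irrotational. There is a sequence of irrotational Schwartz perturbations, tending to $0$ in $W^{k,p}$ for all $k$ and all $2<p\le\infty$, such that each perturbed datum has a finite lifespan for \eqref{KdV}.
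\end{theorem}

\begin{remark}
By \eqref{conv}, $\|\eta(t)\|_{L^\infty}\sim\ell(t)^{-2}$ and $\|\eta(t)\|_{L^2}\sim\ell(t)^{-1}$. A positive volume of fluid concentrates at the origin, since
\[
\lim_{A\to\infty}\lim_{t\to T^*}\int_{|x|\le A\ell(t)}\eta\,dx=\int\eta_*.
\]
\end{remark}

\begin{remark}
For $k=1$, $p=\infty$ and $\delta=1$ we get $T^*\le C/\epsilon$. The data of Theorem \ref{main} have compact spectrum, and their $L^2$ norm is $O(\epsilon^{-1/2})$ independently of $k$, $p$ and $\delta$.
\end{remark}

\subsection{Diagonalization and scaling}

Write $\bv=\bR\psi$ and $u=\eta+i\psi$. Then \eqref{kappa} becomes
\begin{equation}\label{eq}
u_t-i\varphi_\kappa(D)u=Q(u,u),\qquad\varphi_\kappa(\xi)=|\xi|^3-\kappa|\xi|,
\end{equation}
where $Q$ is the symmetric, real bilinear map
\[
Q(u,u')=-\tfrac12\nabla\cdot(\eta\bv'+\eta'\bv)-\tfrac i2|D|(\bv\cdot\bv'),\qquad\eta=\re u,\quad\bv=\im\bR u.
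\]
We also view $\varphi_\kappa$ as a function of $|\xi|$. If $u$ solves \eqref{eq}, then $\lambda^2u(\lambda^3t,\lambda x)$ solves it with $\lambda^2\kappa$ in place of $\kappa$. In particular,
\begin{equation}\label{scale}
\lambda^2u(\lambda^3\epsilon t-T,\lambda x),\qquad\lambda=(\kappa\epsilon)^{-1/2},\quad T\in\R,
\end{equation}
gives a solution of \eqref{KdV}. We are therefore free to choose $\kappa>0$ small. From now on $0\le\kappa\le1$.

\section{Self-similar solutions}

In this section we prove Theorem \ref{profiles} with $C^\infty\cap H^1\cap W^{1,\infty}$ in place of $H^\infty$. This is enough for the rest of the argument, which gives the $H^\infty$ regularity in Section \ref{sec-end}. The notation of this section is not used elsewhere.

Let $r=|x|$, $\eta_*=N(r)$ and $\bv_*=\mathbf W-x$, where $\mathbf W=W(r)x/r$. Since $\ell^2\ell'=-1$, the ansatz \eqref{ansatz} is a solution if
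\[
\nabla\cdot(N\mathbf W+\Delta\mathbf W)=0,\qquad(\Delta N)'+WW'+W-2r=0.
\]
It suffices to solve
\begin{equation}\label{ode}
\Big(W'+\frac Wr\Big)'+NW=0,\qquad\Delta N=B-\tfrac12W^2,\qquad B'=2r-W.
\end{equation}
There are two explicit solutions $(N,W,B)$: the state of rest $(0,r,r^2/2)$, and the drop
\[
\big(\tfrac1{16}(R^2-r^2)^2,\ 0,\ r^2-\tfrac12R^2\big).
\]
We will join them near $r=R$, for suitable large $R$.

We fix a small absolute constant $\delta>0$. The constants in $O(\cdot)$ do not depend on $\delta$ or $R$. The symbol $o(1)$ refers to $R\to\infty$, uniformly in the other shooting parameters.

\subsection{The exterior region}

Set $W=rf$, $N=rn$, $B=\frac12r^2q^2$, $z=\frac23r^{3/2}$ and $h=\frac2{3z}$. A dot denotes $d/dz$. Then \eqref{ode} reads
\begin{equation}\label{odez}
\begin{gathered}
\ddot f+\tfrac72h\dot f+nf=0,\qquad\ddot n+\tfrac72h\dot n+h^2n=\tfrac12(q^2-f^2),\\
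q\dot q=h(2-f-q^2).
\end{gathered}
\end{equation}
Near the state of rest we use the variables
\[
\gamma=q-1,\quad u=f-q,\quad p=q^{-1/2}\Big(\dot f+h\frac{q+2}q\gamma\Big),\quad m=q^{-1/2}\dot n.
\]
With $X=(u,p,n,m)$, they satisfy
\begin{equation}\label{gamma}
\dot\gamma=-h\frac{q+2}q\gamma-\frac{hu}q
\end{equation}
and
\begin{align*}
\dot u&=\sqrt q\,p+hu+\mathcal E,&\dot p&=-\sqrt q\,n-\tfrac72hp+\mathcal E,\\
\dot n&=\sqrt q\,m,&\dot m&=-\sqrt q\,u-\tfrac72hm+\mathcal E,
\end{align*}
where $\mathcal E$ stands for terms $O(|X|^2+h|\gamma||X|+h^2|X|+h^2|\gamma|)$. Put
\[
\zeta=u+n+i(p+m),\qquad x_\pm=n-u\pm(m-p).
\]
Then $u=\frac12\re\zeta-\frac14(x_++x_-)$, and
\begin{equation}\label{diag}
\dot\zeta=-i\sqrt q\,\zeta+hu-\tfrac72ih\im\zeta+\mathcal E,\qquad
\dot x_\pm=\pm\sqrt q\,x_\pm+O(h|X|)+\mathcal E.
\end{equation}

Let $Z=\frac23R^{3/2}\ge\delta^{-2}$, and define the weights
\[
\mathsf e=e^{-(z-Z)/2},\qquad\mathsf a=\frac\delta z\Big(\frac Zz\Big)^{9/5},\qquad\mathsf w=\delta^{3/2}\mathsf e+\mathsf a.
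\]
The shooting parameters are $R$, a number $|\gamma_0|\le\delta^2/2$, and a point $\mathsf x$ of the cylinder $\mathcal C=\{|\zeta|\le1\}\times[-1,1]$. We solve \eqref{odez} with the data
\begin{equation}\label{data}
(\zeta,x_+)(Z)=\mathsf w(Z)\,\mathsf x,\qquad x_-(Z)=4\delta,\qquad\gamma(Z)=\gamma_0.
\end{equation}

\begin{lemma}\label{ext}
There is a continuous map $\Psi(\mathsf x,\gamma_0,R)\in\mathbb C\times\R$, equal to $\mathsf x$ for $\mathsf x\in\partial\mathcal C$, with the following property. If $\Psi=0$, the solution exists for all $z\ge Z$ and
\begin{equation}\label{block}
|\zeta|,|x_+|\le\mathsf w,\qquad|x_-|\le4\delta\mathsf e+\mathsf a,\qquad|\gamma|\le\delta^2(Z/z)^{9/5}.
\end{equation}
\end{lemma}

\begin{proof}
We use Wa\.zewski's argument. As long as \eqref{block} holds, $|X|\lesssim\delta\mathsf e+\mathsf a$ and $\mathcal E=O(\delta^2\mathsf e+\delta\mathsf a/z)$. Since $\frac{2(q+2)}{3q}\ge\frac{19}{10}$, \eqref{gamma} gives
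\[
|\gamma(z)|\le(Z/z)^{19/10}\big(\delta^2/2+O(\delta/Z)\big).
\]
So the bound on $\gamma$ is never attained. Neither is the bound on $x_-$, because at a first contact we would have
\[
\tfrac d{dz}|x_-|=-\sqrt q(4\delta\mathsf e+\mathsf a)+O(\delta^2\mathsf e+\mathsf a/z)<\tfrac d{dz}(4\delta\mathsf e+\mathsf a).
\]
If $|x_+|=\mathsf w$, then $\frac d{dz}|x_+|>0>\dot{\mathsf w}$. If $|\zeta|=\mathsf w$, we use
\[
\tfrac d{dz}|\zeta|\ge-\tfrac72h|\zeta|-\tfrac14h|x_++x_-|-|\mathcal E|
\]
and obtain
\[
\tfrac d{dz}(|\zeta|-\mathsf w)\ge\Big(\frac{\delta^{3/2}}2-O(\delta^2)\Big)\mathsf e+\Big(\frac{14}5-\frac83-O(\delta)\Big)\frac{\mathsf a}z>0.
\]
Hence the first $z_*\in[Z,\infty]$ at which $\max(|\zeta|,|x_+|)=\mathsf w$ depends continuously on the parameters. Set $\Psi=e^{Z-z_*}(\zeta,x_+)(z_*)/\mathsf w(z_*)$ if $z_*<\infty$, and $\Psi=0$ otherwise.
\end{proof}

When \eqref{block} holds, we have as $r\to\infty$
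\begin{equation}\label{decay}
W-r=O(r^{-1.7}),\qquad N=O(r^{-3.2}),\qquad W'-1,\ N'=O(r^{-2.7}),
\end{equation}
with constants that now depend on $R$. Moreover $\int_R^\infty|N|r\,dr\lesssim R^{3/2}$.

\subsection{The transition layer}

We now continue the solution of \eqref{data} towards the origin, for arbitrary values of the parameters. Set $r=Rs$, $W=Rw$, $N=R^4\mathsf n$ and $B=R^2\mathsf b$. Then
\begin{equation}\label{odes}
\Big(w'+\frac ws\Big)'+R^6\mathsf nw=0,\qquad(s\mathsf n')'=s\big(\mathsf b-\tfrac12w^2\big),\qquad\mathsf b'=2s-w,
\end{equation}
with $\mathsf n(1),\mathsf n'(1)=o(1)$ and $\mathsf b(1)=\frac12(1+\gamma_0)^2$. We use the Sonin function
\[
e=w^2+\frac{(w'+w/s)^2}{R^6\mathsf n}=s^2\Big(f^2+\frac{(\dot f+2hf)^2}n\Big).
\]

\begin{lemma}\label{layer}
For large $R$ the solution exists on $\frac45\le s\le1$, where $\mathsf n>0$. Moreover $e(\frac45)+\int_{4/5}^1w^2ds=o(1)$.
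\end{lemma}

\begin{proof}
By \eqref{data}, at $z=Z$ we have $q=1+O(\delta^2)$ and
\[
(f,\dot f,n,\dot n)=(1-\delta,\delta,\delta,-\delta)+O(\delta^{3/2}).
\]
Thus $E:=f^2+\dot f^2/n\le q^2-\delta/2$ at this point.

Consider first the limit system
\[
\ddot f+nf=0,\qquad\ddot n=\tfrac12(q^2-f^2),\qquad\dot q=0,
\]
for $z\le0$, with such data at $z=0$. We have $\dot E=-\dot n\dot f^2/n^2$. As long as $n>0$ and $\dot n<0$, $E$ does not increase when $z$ decreases, and so $\delta/4\le\ddot n\le1$. These signs therefore persist for all $z\le0$, and $n$ grows quadratically. With $g=\frac12\dot nn^{-3/2}$ one computes
\[
\tfrac d{dz}\big(\sqrt n\,E+gf\dot f\big)=\dot gf\dot f.
\]
Here $|g|\le C_\delta\langle z\rangle^{-2}$, $|\dot g|\le C_\delta\langle z\rangle^{-3}$ and $|f\dot f|\le\sqrt nE\le C_\delta\langle z\rangle$. It follows that $E\le C_\delta\langle z\rangle^{-1}$.

Let $\varepsilon>0$ be small. By continuous dependence there is $L$ such that, for large $R$, the solution of \eqref{odez} is bounded with $n>0$ on $[Z-L,Z]$, and satisfies $e\le\varepsilon$ and $\mathsf n'<0$ at $z=Z-L$. This point corresponds to $s=s_L=1-o(1)$.

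For $\frac45\le s\le s_L$, as long as $\mathsf n>0$ and $\mathsf n'<0$, \eqref{odes} gives $e'\ge-2w^2/s\ge-2e/s$. Hence $e\le2\varepsilon$, and
\[
\mathsf b-\tfrac12w^2=\mathsf b(1)-1+s^2+\int_s^1w-\tfrac12w^2>\tfrac1{10}.
\]
So $(s\mathsf n')'>0$, and the signs of $\mathsf n$ and $\mathsf n'$ persist down to $s=\frac45$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The interior region and the matching}

\begin{proof}[Proof of Theorem \ref{profiles}]
On $0<s\le\frac45$ we first solve a truncated system. In the first equation of \eqref{odes} we replace $\mathsf n$ by its projection $\tilde{\mathsf n}$ on $[\frac1{200},1]$. In the other two we replace $w$ by its projection $\tilde w$ on $[-\delta^3s^{-1/2},\delta^3s^{-1/2}]$. On $(\frac45,1]$ we set $\tilde w=w$ and $\tilde{\mathsf n}=\mathsf n$. The solution then exists on $(0,1]$ and depends continuously on the parameters.

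For large $R$, Lemma \ref{layer} gives
\begin{equation}\label{b}
\mathsf b=s^2-\tfrac12+\gamma_0+O(\delta^3)\quad\text{on }(0,1].
\end{equation}
Therefore the flux at the origin,
\[
\mathcal F=\lim_{s\to0}s\mathsf n'(s)=\mathsf n'(1)-\int_0^1s\big(\mathsf b-\tfrac12\tilde w^2\big)ds=-\tfrac12\gamma_0+O(\delta^3),
\]
is continuous in the parameters, and has the sign of $-\gamma_0$ when $|\gamma_0|=\delta^2/2$.

The function $y=\sqrt s\,w$ solves
\begin{equation}\label{y}
y''+\Big(R^6\tilde{\mathsf n}-\frac3{4s^2}\Big)y=0.
\end{equation}
This linear equation has a unique solution $y_0$ with $s^{-3/2}y_0\to1$ at $0$. It is given by a Volterra equation, and so is continuous in the parameters. Let $\vartheta$ and $\vartheta_0$ be the continuous arguments of $y'+iy$ and $y_0'+iy_0$, normalized by $\vartheta(1)\in(0,\pi)$ and $\vartheta_0(0+)=0$. These angles cross the multiples of $\pi$ only upwards, so $\vartheta(\frac45)<\pi$. By Sturm's comparison theorem, $\vartheta_0(\frac45)\to\infty$ uniformly as $R\to\infty$. Hence the continuous function $\Theta=\vartheta_0(\frac45)-\vartheta(\frac45)$ tends to $+\infty$ uniformly.

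Take any large $R_1$. Choose an integer $j$ such that $\Theta<j\pi$ whenever $R=R_1$. Then choose $R_2>R_1$ such that $\Theta>j\pi$ whenever $R=R_2$. The field $(\Psi,-\mathcal F,\Theta-j\pi)$ points outwards on the boundary of
\[
\mathcal C\times[-\delta^2/2,\delta^2/2]\times[R_1,R_2].
\]
By Brouwer's theorem it has a zero, which we now fix.

Let us check that the truncations are inactive. Since $\mathcal F=0$, \eqref{b} and Lemma \ref{layer} give
\[
\mathsf n=\tfrac1{16}(1-s^2)^2+O(\delta^2)\quad\text{in }C^1((0,1]).
\]
In particular $\frac1{200}<\mathsf n<\frac18$ on $(0,\frac45]$, and $\tilde{\mathsf n}=\mathsf n$. By \eqref{y}, the function $e_1=y^2+y'^2/(R^6\mathsf n)$ satisfies $|e_1'|\lesssim(1+R^{-3}s^{-2})e_1$ there. So $y^2\lesssim e_1(\frac45)\lesssim e(\frac45)=o(1)$ on $[R^{-3},\frac45]$. Since $\Theta=j\pi$, $y$ is a multiple of $y_0$. On $(0,R^{-3})$ the coefficient in \eqref{y} is negative, so $|y|$ increases there. Thus $|y|<\delta^3$ on $(0,\frac45]$, and $\tilde w=w$.

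We have solved \eqref{ode} on $(0,\infty)$, with $\mathbf W$, $N$ and $B$ Lipschitz near the origin. Hence the equations
\[
\Delta\mathbf W+N\mathbf W=0,\qquad\Delta N=B-\tfrac12|\mathbf W|^2,\qquad\nabla B=2x-\mathbf W
\]
hold in $\mathcal D'(\R^2)$, and the solution is smooth by elliptic regularity. It decays as in \eqref{decay} because $\Psi=0$. Finally,
\[
N(0)=R^4\big(\tfrac1{16}+O(\delta^2)\big),\qquad\int_{\R^2}N\,dx=R^6\big(\tfrac\pi{48}+O(\delta^2)\big).
\]
As $R_1$ is arbitrarily large, we obtain infinitely many profiles.
\end{proof}

\section{Dispersive estimates}

The errors created by the short waves will be small only in Sobolev spaces of negative order. We therefore need a Cauchy theory below $L^2$. Fix
\[
\sigma=0.1,\qquad\beta=0.502,\qquad\beta'=0.495,
\]
and let $\cH=H^{-\sigma}(\R^2;\mathbb C)$, viewed as a real Hilbert space, with norm $\|\cdot\|$. The Bourgain spaces are defined by
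\[
\|z\|_{X^{s,\alpha}}=\|e^{-it\varphi_\kappa(D)}z\|_{H^\alpha_tH^s_x}.
\]
For an interval $I$ with left end $t_0$ and $|I|\le3$, we denote by $X(I)$ and $Y(I)$ the restrictions of $X^{-\sigma,\beta}$ and $X^{-\sigma,-\beta'}$. We recall from \cite{GTV} that $X(I)\hookrightarrow C(I;\cH)$, and that the solution of $z_t-i\varphi_\kappa(D)z=F$ satisfies
\begin{equation}\label{lin}
\|z\|_{X(I)}\lesssim\|z(t_0)\|+|I|^{1-\beta-\beta'}\|F\|_{Y(I)}.
\end{equation}
The same holds for any $s$ in place of $-\sigma$ and any real symbol, with the same constants. To compare different values of $\kappa$, we identify $z$ with $e^{-i(t-t_0)\varphi_\kappa(D)}z$. The spaces then no longer depend on $\kappa$, but $Q$ does.

\subsection{The bilinear estimate}

\begin{proposition}\label{bil}
For $s\ge-\sigma$, uniformly in $\kappa\in[0,1]$,
\begin{equation}\label{smooth}
\|Q(z,z')\|_{X^{s+1/20,-\beta'}}\lesssim\|z\|_{X^{s,\beta}}\|z'\|_{X^{s,\beta}}.
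\end{equation}
The bilinear map $Q:X(I)\times X(I)\to Y(I)$ is H\"older continuous in $\kappa$, in norm, with some exponent $c_0\in(0,1)$. For each $z\in X(I)$, the operator $Q(z,\cdot):X(I)\to Y(I)$ is compact.
\end{proposition}

The proof relies on the next lemma. The use of Loomis--Whitney inequalities for such estimates follows \cite{BHHT}. The affine inequality will be enough here.

\begin{lemma}\label{tri}
Let $N,L_i\ge1$ and $\iota_i=\pm1$. Let $f_i\ge0$, $i=1,2,3$, have norm one in $L^2(\R^3)$ and be supported in $\{|\tau-\iota_i\varphi_\kappa(\xi)|\le L_i,\ |\xi|\le2N\}$. Assume that $\langle\xi\rangle\sim N$ on one of the supports. Then
\[
\mathcal T:=(f_1*f_2*f_3)(0)\lesssim N^{-5/4}\log(2N)\,(L_1L_2L_3)^{1/2}.
\]
\end{lemma}

\begin{proof}
Young's inequality gives
\begin{equation}\label{triv}
\mathcal T\lesssim N(L_1L_2L_3)^{1/6},
\end{equation}
so we may take $N$ large. By symmetry we integrate only over $r_1\ge r_2\ge r_3$, where $r_i=|\xi_i|$. There $r_1\sim r_2\sim N$.

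We use two standard bounds. The Stein--Tomas theorem \cite{St} and scaling give $\|e^{it\varphi_\kappa(D)}g\|_{L^4(\R^3)}\lesssim N^{-1/4}\|g\|_{L^2}$ at frequencies $\sim N$. Hence
\[
\|f_i*f_j\|_{L^2}\lesssim N^{-1/2}(L_iL_j)^{1/2}\quad\text{if }r_i\sim r_j\sim N.
\]
If $r_3\le M\ll N$, the group velocities of the waves $i\ne3$ and $3$ differ by $\gtrsim N^2$. The Cauchy--Schwarz inequality then gives
\[
\|f_i*f_3\|_{L^2}\lesssim M^{1/2}N^{-1}(L_iL_3)^{1/2}.
\]
These bounds settle the case $\max L_i\ge N^{3/2}$. They also settle the region $r_3\le C_0N^{-1/2}$, where $C_0$ is a large constant.

There remain $O(\log N)$ regions $r_3\sim M\ge C_0N^{-1/2}$, in which
\begin{equation}\label{res}
\Big|\sum_i\iota_i\varphi_\kappa(r_i)\Big|\lesssim N^{3/2}.
\end{equation}
This forces $\iota_2=-\iota_1$ and $(3r_2^2-1)(r_1-r_2)\le r_2^2r_3+O(N^{3/2})$. Thus $r_1-r_2\le r_3/2$, and Heron's formula gives $|\xi_1\wedge\xi_2|\ge\frac34r_2r_3$. The vectors $(1,-c_i\xi_i)$, with $c_i=\iota_i(3r_i-\kappa/r_i)$, are normal to the three characteristic surfaces. The absolute value of their determinant is
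\[
\mathsf D=|c_1c_2+c_3(c_1+c_2)|\,|\xi_1\wedge\xi_2|\ge(9r_2^2-O(1))|\xi_1\wedge\xi_2|\gtrsim N^3M.
\]

Tile the frequency plane by squares of side $N^{-1/2}$. On the relevant squares $\varphi_\kappa$ is affine up to $O(1)$. For each contributing triple $(S_1,S_2,S_3)$, we linearize at a point of the domain of integration. Then $f_i1_{S_i}$ is supported in a slab where $\tau-c_i\xi_i\cdot\xi$ varies by $O(L_i)$. Take these three linear forms as coordinates. On the physical side, apply Bernstein's inequality in the $i$-th variable to the $i$-th factor, and then the Loomis--Whitney inequality
\[
\int_{\R^3}g_1(x_2,x_3)g_2(x_1,x_3)g_3(x_1,x_2)\,dx\le\prod_i\|g_i\|_{L^2}.
\]
The triple contributes at most $C\mathsf D^{-1/2}(L_1L_2L_3)^{1/2}\prod\|f_i1_{S_i}\|_{L^2}$.

Fix $S_1$, with center $\xi_1$. The points $\xi_3$ of the contributing squares $S_3$ still satisfy \eqref{res}, with $r_2=|\xi_1+\xi_3|$, and $|\xi_1\wedge\xi_3|\gtrsim NM$. In the bipolar coordinates $(r_2,r_3)$ the area element is thus $\lesssim dr_2dr_3$. For each $r_3$, \eqref{res} confines $r_2$ to an interval of length $O(N^{-1/2})$. So there are $O(MN^{1/2})$ such squares. Any two squares of a triple leave $O(1)$ choices for the third. The Cauchy--Schwarz inequality now bounds the sum over all triples by
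\[
C(MN^{1/2})^{1/2}(N^3M)^{-1/2}(L_1L_2L_3)^{1/2}=CN^{-5/4}(L_1L_2L_3)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{bil}]
The geometric mean of Lemma \ref{tri} and \eqref{triv}, with weights $\frac{49}{50}$ and $\frac1{50}$, gives $\mathcal T\lesssim N^{-6/5}(L_1L_2L_3)^{0.494}$. We argue by duality and dyadic decomposition. For input frequencies $N_1,N_2$ and output frequency $N_3$, with maximum $N$, the weight is
\[
N_3^{1+s+1/20}(N_1N_2)^{-s}\lesssim N^{1+\sigma+1/20}=N^{6/5-1/20}.
\]
All the sums converge, and \eqref{smooth} follows.

The same bound shows that cutting all frequencies at $N$ changes $Q$ by $O(N^{-1/21})$ in norm. The truncated map is Lipschitz in $\kappa$ with constant $O(N^4)$. This gives the H\"older continuity. For compactness we may truncate in the same way, and assume by density that $z$ and $\bR z$ are Schwartz functions. Rellich's theorem then applies.
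\end{proof}

By \eqref{lin} and \eqref{smooth}, equation \eqref{eq} is locally well-posed in $\cH$, with uniqueness in $X(I)$. Iterating \eqref{smooth} shows that a solution in $X(I)$ with datum in $H^\infty$ belongs to $C(I;H^\infty)$. We also need a stability statement for the problem
\begin{equation}\label{pert}
z_t-i\varphi_\kappa(D)z=Q(z,z)+\mathcal Lz+F,\qquad z(t_0)=f,
\end{equation}
where $\mathcal L:X(I)\to Y(I)$ is a bounded operator.

\begin{lemma}\label{stab}
Let $z_0$ solve \eqref{pert} for $(\kappa,\mathcal L,F,f)=(\kappa_0,0,F_0,f_0)$, with $\|z_0\|_{X(I)}\le M$. If
\[
\varepsilon=|\kappa-\kappa_0|^{c_0}+\|\mathcal L\|_{X\to Y}+\|F-F_0\|_{Y(I)}+\|f-f_0\|
\]
is small in terms of $M$, then \eqref{pert} has a solution with $\|z-z_0\|_{X(I)}\le C_M\varepsilon$. This solution depends smoothly on $(\mathcal L,F,f)$.
\end{lemma}

\begin{proof}
Divide $I$ into intervals whose length is small in terms of $M$. By \eqref{lin} and \eqref{smooth}, the equation linearized at $z_0$ has a solution operator $\cH\times Y(I)\to X(I)$ of norm at most $C_M$. The lemma follows from the contraction principle for $z-z_0$.
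\end{proof}

\subsection{Smoothing estimates and sparse waves}

Consider a finite sum $w=\sum_jw_j$. Assume that the spatial spectrum of $w_j$ lies in $\{\mu_j\le|\xi|\le2\mu_j\}$, where $\mu_{j+1}\ge2\mu_j>0$, and that, for some points $y_j$,
\begin{equation}\label{sparse}
|w_j|+|\bR w_j|\le\frac\theta{\mu_j}\Big(\frac{\Lambda\mu_j^2}{|x-y_j|}\Big)^\gamma\quad\text{on }I\times\R^2.
\end{equation}
We say that $w$ is {\it $\theta$-sparse} on $I$ if this holds with $\Lambda=1$ for all $\gamma\in[\frac12,\frac23]$. Such a wave may be very large in $\cH$. Nevertheless it is a small perturbation of the linear flow.

\begin{lemma}\label{small}
(i) If $w$ is $\theta$-sparse on $I$, then $\|Q(w,z)\|_{Y(I)}\le C\theta\|z\|_{X(I)}$.

(ii) Let $\Lambda\ge1$ and $\mu_j\ge100$. If \eqref{sparse} holds for all $\gamma\in[0,\frac23]$, the same estimate holds in the spaces built on the symbol $\Lambda\varphi_\kappa$.

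In both cases $C$ is an absolute constant.
\end{lemma}

\begin{proof}
For $N\ge2$, $y\in\R^2$ and $0\le\gamma\le0.49$, we have
\begin{equation}\label{kato}
\big\||x-y|^{-\gamma}P_Nz\big\|_{L^2_{t,x}}\lesssim(\Lambda N^2)^{-\gamma}\|P_Nz\|_{X^{0,\beta'}}.
\end{equation}
Indeed, at modulation $\sim L$ and fixed $\tau$, the spectrum lies in an annulus of width $O(L/(\Lambda N^2))$. By the trace lemma \cite{AH}, the $L^2$ norm of this piece on $\{|x-y|\le\rho\}$ is at most $C(\rho L/(\Lambda N^2))^{1/2}$ times its full $L^2$ norm. Summing over dyadic $\rho\le\Lambda N^2/L$ gives the factor $(L/(\Lambda N^2))^\gamma$, and the sum over $L$ converges. For $N=1$, \eqref{kato} holds if $\gamma=0$, and also if $\Lambda=1$ by Bernstein's inequality.

Apply \eqref{kato} to the input with the exponent $\gamma_1$, and to the dual function with the exponent $\gamma_2$. Use \eqref{sparse} with $\gamma=\gamma_1+\gamma_2$. The norm of $P_{N_2}Q(w_j,P_{N_1}\cdot):X\to Y$ is then
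\[
\lesssim\theta\,\frac{N_2}{\mu_j}\Big(\frac{N_1}{N_2}\Big)^\sigma\Big(\frac{\mu_j}{N_1}\Big)^{2\gamma_1}\Big(\frac{\mu_j}{N_2}\Big)^{2\gamma_2}.
\]
If $\min(N_1,N_2)\ge\mu_j/16$, then $N_1\sim N_2$. We take $\gamma_1=\gamma_2=\frac13$ and get $\theta(\mu_j/N_1)^{1/3}$, which is summable in $j$.

Otherwise $\max(N_1,N_2)\sim\mu_j$, which leaves $O(1)$ values of $j$. In case (i) we take the exponent $0.49$ for the high frequency and $0.01$ for the low one. In case (ii) we take both exponents equal to $0$. The bound is at most $C\theta\min(N_1/N_2,N_2/N_1)^{0.08}$. Schur's test concludes the proof.
\end{proof}

By duality, \eqref{kato} with $\Lambda=1$ also gives
\begin{equation}\label{dual}
\|P_N\mathsf m(D)G\|_{Y(I)}\lesssim N^{-0.08}\big\||x-y|^{0.49}G\big\|_{L^2(I\times\R^2)}\quad\text{if }|\mathsf m(\xi)|\le|\xi|.
\end{equation}

\section{Steering by short waves}

This section is devoted to the following result.

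\begin{theorem}\label{steer}
Let $\kappa\in[0,1]$ and $\theta>0$. Let $\mathbb B$ be a closed ball in a finite dimensional affine subspace of $\cH$. There are finitely many solutions $w_j$ of $w_t=i\varphi_\kappa(D)w$, with $\widehat w_j(0)\in C_0^\infty(\R^2\setminus\{0\})$, and continuous functions $c_j:\mathbb B\to[0,1]$, such that $w_h=\sum_jc_j(h)w_j$ has the following properties for all $h\in\mathbb B$.

(i) $w_h$ is $\theta$-sparse on $[1,2]$, and $\|Q(w_h,w_h)\|_{Y([1,2])}\le\theta$.

(ii) For every integer $T\ge1$, the solution of \eqref{eq} with $u(-T)=w_h(-T)$ exists on $[-T,1]$, and
\[
\|u(1)-w_h(1)-h\|\le\theta.
\]

(iii) $\|(w_h,\bR w_h)(-T)\|_{W^{k,p}}\le C_kT^{-(1-2/p)}$ for all $k$, $2\le p\le\infty$ and $T\ge1$.
\end{theorem}

We first reach $h$ by means of an external force. We then imitate this force with free waves.

\subsection{Control by a pressure}

\begin{lemma}\label{control}
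For each $\varepsilon>0$ there are continuous families $z_h\in X([0,1])$ and $f_h\in L^2([0,1]\times\R^2;\R)$, $h\in\mathbb B$, such that
\[
\partial_tz_h-i\varphi_\kappa(D)z_h=Q(z_h,z_h)+if_h,\qquad z_h(0)=0,\qquad\|z_h(1)-h\|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $\phi(t,x)$ be real, smooth and compactly supported in $x$, with $\phi(0)=0$. Solve the transport equation
\begin{equation}\label{transport}
\eta_t+\nabla\cdot(\eta\nabla\phi)+(\kappa+\Delta)\Delta\phi=0,\qquad\eta(0)=0.
\end{equation}
Then $z=\eta+i|D|\phi$ solves the forced equation with
\[
f=|D|\big(\phi_t+(\kappa+\Delta)\eta+\tfrac12|\nabla\phi|^2\big).
\]
The spaces $\partial_{x_1}C_0^\infty$ and $|D|C_0^\infty$ are dense in $L^2$. So it suffices to reach approximately $\eta=\partial_{x_1}g_h$ and $\phi=\phi_h$, where $g_h,\phi_h\in C_0^\infty$ are real and affine in $h$.

On a first time interval take
\[
\phi=n^{-2}A(t,x)\sin\vartheta,\qquad\vartheta=n(x_1-\iota t),\qquad\iota=\pm1,
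\]
with $A\in C_0^\infty$ and $n$ large. Then
\[
(\kappa+\Delta)\Delta\phi=n^2A\sin\vartheta+nG_1+G_0+O(n^{-1}),
\]
where $G_0$ and $G_1$ have mean zero in $\vartheta$. We insert $n\eta_1+\eta_0+n^{-1}\eta_{-1}$ in \eqref{transport}, where the $\eta_j(t,x,\vartheta)$ are trigonometric polynomials in $\vartheta$. The order $n^2$ gives $\eta_1=-\iota A\cos\vartheta$. The order $n$ gives
\[
\iota\partial_\vartheta\eta_0=\partial_t\eta_1+\partial_\vartheta(\eta_1A\cos\vartheta)+G_1,
\]
which determines $\eta_0$ up to its mean $\bar\eta_0$. The order $1$ can be solved for $\eta_{-1}$ provided that its mean vanishes, that is,
\[
\partial_t\bar\eta_0=\tfrac\iota2\partial_{x_1}(A^2).
\]
The residual is $O(n^{-1})$ in $L^2$, and $\Delta\phi$ is bounded uniformly in $n$. By the energy estimate, the error is $O(n^{-1})$ in $L^2$. The oscillating terms vanish outside the support of $A$. Hence this step adds $\frac\iota2\partial_{x_1}\int A^2dt+O(n^{-1})$ to $\eta$.

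Let $\chi\in C_0^\infty$ equal $1$ on the supports of all the $g_h$. We perform this step for $\iota=1$ and then for $\iota=-1$, on disjoint time intervals, with
\[
A=\tfrac12\chi_\iota(t)(g_h+\iota\chi),\qquad\int\chi_\iota^2dt=2.
\]
The result is $\eta=\partial_{x_1}g_h+O(n^{-1})$ in $L^2$. Finally we bring $\phi$ from $0$ to $\phi_h$ during a time interval $[1-\tau,1]$. This changes $\eta$ by $O(\tau+n^{-1})$. All these estimates are uniform in $h$.
\end{proof}

We call {\it elementary} a triple $(m,g,y)$ with $m\in C_0^\infty((0,1);\R)$, $y\in\R^2$, and $g\in C^\infty(\mathbb S^1;\R)$ supported in an arc of length $\frac1{10}$. We write $r=|x-y|$ and $e=(x-y)/r$. The associated {\it elementary force} is
\begin{equation}\label{elem}
F=-\frac i4m(t)^2\,|D|\Big(\frac{\rho(e)}r\Big),\qquad\rho(e)=g(e)^2+g(-e)^2.
\end{equation}
These are the forces that short waves will produce. They come from a nonnegative pressure, but this sign is not an obstruction.

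\begin{lemma}\label{cone}
Let $f\in L^2([0,1]\times\R^2;\R)$, extended by zero in time. Then $if$ is a limit in $Y([-1,2])$ of finite sums of elementary forces.
\end{lemma}

\begin{proof}
Since $\rho$ is even, the Fourier transform of $|D|(\rho(e)/r)$ is $2\pi\rho(\xi^\perp/|\xi|)e^{-iy\cdot\xi}$. We claim that the finite sums of these distributions are dense in the real space $H^{-5/4}$.

They form a convex cone. If the claim fails, the Hahn--Banach theorem gives a real $\phi\ne0$ in $H^{5/4}$ such that, for all $\rho$ and $y$,
\[
\int_{\mathbb S^1}\rho(\omega^\perp)K_\omega(y\cdot\omega)\,d\omega\ge0,\qquad K_\omega(s)=\int_\R|k|\widehat\phi(k\omega)e^{iks}dk.
\]
For almost every $\omega$ the function $K_\omega$ is continuous. Letting $g$ concentrate, with $y\in\mathbb Q^2$, we find that $K_\omega\ge0$ for almost every $\omega$. On the other hand, for almost every $\omega$,
\begin{align*}
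\int K_\omega(s)e^{-\varepsilon^2s^2}ds&\lesssim\frac1\varepsilon\int|k||\widehat\phi(k\omega)|e^{-\frac{k^2}{4\varepsilon^2}}dk\\
&\lesssim\Big(\int|k||\widehat\phi(k\omega)|^2e^{-\frac{k^2}{4\varepsilon^2}}dk\Big)^{1/2}\longrightarrow0
\end{align*}
as $\varepsilon\to0$. So $K_\omega=0$ and $\phi=0$, a contradiction.

Since $\langle\varphi_\kappa(\xi)\rangle\sim\langle\xi\rangle^3$ and $3\beta'>\frac54$, we have $\|m^2G\|_Y\le C_m\|G\|_{H^{-5/4}}$ for $G=G(x)$. Hence all the functions $im(t)^2G(x)$, with $G\in L^2$ real, can be approximated. Their span is dense in $iL^2([0,1]\times\R^2;\R)$, because every function of $C_0^\infty((0,1);\R)$ is a difference of two squares of such functions.
\end{proof}

\subsection{Converging waves}

Given an elementary triple and a large $\mu$, we define a solution of the linear equation by
\begin{equation}\label{wave}
w(t,x)=\mu^2\int_0^\infty\!\!\int_{\mathbb S^1}e^{i\mu k\omega\cdot(x-y)+it\varphi_\kappa(\mu k)-i\mu^3S(k)}\alpha(k)g(\omega)\,d\omega\,dk,
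\end{equation}
where
\[
S'(k)=30k^2(k-1),\qquad\alpha(k)=\frac{\sqrt{30k^3}}{2\pi}\,m(10(k-1)).
\]
Its spectrum lies in $\mu\le|\xi|\le1.1\mu$. The frequency $\mu k$ reaches the point $y$ at about the time $10(k-1)$. We set
\[
\bw=(w,\bR w),\qquad G=\big(|\bR w|^2,\ \im(\bar w\bR w)\big).
\]

\begin{lemma}\label{wkb}
The following holds for $t\le2$ and every $K$, with constants independent of the large parameter $\mu$.

(i) $|\bw|\lesssim\min(\mu^{1/2},(r\langle t\rangle)^{-1/2})$ and $|\nabla G|\lesssim r^{-2}\langle t\rangle^{-1}$.

(ii) $|\bw|+|\nabla\bw|\lesssim(\mu\langle t\rangle+r)^{-K}$ if $r\ge20\mu^2\langle t\rangle$, and also if $t\le-1$ and $r\le\mu^2|t|$.

(iii) $|\bw|\lesssim r^{-1/2}(\mu r)^{-K}$ if $e$ and $-e$ are both at distance at least $\frac1{100}$ from $\supp g$.

(iv) For fixed $t$ and $x\ne y$, as $\mu\to\infty$,
\[
G\longrightarrow G_\infty=\frac{m(t)^2}r\big(g(e)^2+g(-e)^2,\ (g(e)^2-g(-e)^2)e\big).
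\]
\end{lemma}

\begin{proof}
The function $\bR w$ is given by \eqref{wave} with $i\omega g$ in place of $g$, so both components of $\bw$ are treated alike. For $\lambda\ge1$, stationary phase on the circle \cite{St} gives
\[
\int_{\mathbb S^1}e^{i\lambda\omega\cdot e}g(\omega)\,d\omega=\sum_\pm e^{\pm i\lambda}g_\pm(\lambda,e).
\]
Here $g_\pm$ is a symbol of order $-\frac12$ in $\lambda$, smooth in $e$, with leading term $(2\pi/\lambda)^{1/2}e^{\mp i\pi/4}g(\pm e)$. It decays rapidly when $\pm e$ stays away from $\supp g$.

For $r\ge1/\mu$ we are left with two integrals in $k$. Their phases satisfy
\begin{align*}
\partial_k\Phi_\pm&=\mu^3\big[\mu^{-2}(\pm r-\kappa t)+3k^2(t-10(k-1))\big],\\
\partial_k^2\Phi_\pm&=\mu^3\big[6k(t-10(k-1))-30k^2\big]\le-c\mu^3\langle t\rangle
\end{align*}
for $0.9\le k\le1.2$ and $t\le2$. In the regions of (ii) we have $|\partial_k\Phi_\pm|\gtrsim\mu^3\langle t\rangle+\mu r$ on $\supp\alpha$, and we integrate by parts. Elsewhere we use stationary phase with the large parameter $\mu^3\langle t\rangle$. The normalized phase depends on $x$ only through the bounded parameter $r/(\mu^2\langle t\rangle)$. Up to rapidly decaying terms, we obtain
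\[
\bw=\sum_\pm e^{i\Psi_\pm}A_\pm,\qquad|\nabla\Psi_\pm|\lesssim\mu,\qquad|A_\pm|+r|\nabla A_\pm|\lesssim(r\langle t\rangle)^{-1/2},
\]
where $\Psi_\pm$ is the critical value. The last bound gains a factor $(\mu r)^{-K}$ if $\pm e$ stays away from $\supp g$. This is always the case for one of the two signs. The phases cancel in the diagonal terms of $G$, and this gain controls the cross terms. This proves (i) and (iii) for $r\ge1/\mu$.

For $r\le1/\mu$ we treat the angular integral as part of the amplitude. The same argument gives (ii), and $|\bw|+\mu^{-1}|\nabla\bw|\lesssim(\mu/\langle t\rangle)^{1/2}$, which implies (i) and (iii).

In (iv), the critical point converges to $k=1+t/10$, where $\mu^{-3}\partial_k^2\Phi_\pm=-30k^2$. So the squared modulus of the first component of $A_\pm$ tends to
\[
\frac{2\pi}{kr}\cdot\frac{2\pi}{30k^2}\,\alpha(k)^2g(\pm e)^2=\frac{m(t)^2g(\pm e)^2}r.
\]
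The leading term of the second component is $\pm ie$ times that of the first.
\end{proof}

By (i) and (ii), the wave $w$ satisfies \eqref{sparse} for $t\le2$, with $\Lambda=1$, $\gamma\in[\frac12,\frac23]$, and a constant that depends only on $(m,g)$. Similarly, for every $\Lambda\ge1$, the function $\Lambda w(\Lambda t,x)$ satisfies \eqref{sparse} on $[-2,-1]$ for all $\gamma\in[0,\frac23]$. We also have
\begin{equation}\label{L4}
\begin{aligned}
&\|\bw(t)\|_{L^4}^4\lesssim\log\mu&&\text{for }-1\le t\le2,\\
&\|\bw(t)\|_{L^4}^2+\mu\|\bw(t)\|_{L^\infty}\lesssim|t|^{-1}&&\text{for }t\le-1.
\end{aligned}
\end{equation}

\subsection{The mean stress}

Take a finite list of elementary triples $(m_j,g_j,y_j)$, with forces $F_j$. Let $w_j$ be the wave \eqref{wave} of the $j$-th triple at the frequency $\mu_j=100^j\mu$, and let $w=\sum_jc_jw_j$ with $c_j\in[0,1]$. In the next lemma the constants may depend on the list.

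\begin{lemma}\label{stress}
Uniformly in the coefficients $c_j$,
\begin{equation}\label{limit}
Q(w,w)\longrightarrow\sum_jc_j^2F_j\quad\text{in }Y([-1,2])\quad\text{as }\mu\to\infty.
\end{equation}
Moreover, there is a function $w^\flat$ such that, for $n\ge2$ and $t\le-1$,
\begin{equation}\label{flat}
\|w^\flat\|_{X([-n,1-n])}\lesssim\mu^{-2/5}n^{-1},\qquad\|F^\flat(t)\|_{L^2}\lesssim\mu^{-2}t^{-2},
\end{equation}
where $F^\flat=Q(w,w)+2Q(w,w^\flat)-(\partial_t-i\varphi_\kappa(D))w^\flat$.
\end{lemma}

\begin{proof}
Expand $Q(w,w)$ into complex bilinear expressions of the $w_j$ and $\bar w_j$. There are three kinds of terms.

\smallskip
\noindent{\it (a) The pairs $(w_j,\bar w_j)$.} Such a pair contributes
\[
-c_j^2\Big(\tfrac12\nabla\cdot\im(\bar w_j\bR w_j)+\tfrac i4|D||\bR w_j|^2\Big).
\]
The vector part of $G_\infty$ is divergence free in $\mathcal D'(\R^2)$, since $g(e)^2-g(-e)^2$ has mean zero. So replacing $G$ by $G_\infty$ gives exactly $c_j^2F_j$.

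Split $G-G_\infty$ by a smooth cut-off at $r\sim r_0$. The inner part is $O(1/r)$ and tends to $0$ pointwise. Its contribution tends to $0$ in $Y([-1,2])$ by \eqref{dual} and dominated convergence. The gradient of the outer part is $O(1/r_0)$ in $L^2$, uniformly in $\mu$. Letting $r_0\to\infty$, we see that these terms converge to $\sum c_j^2F_j$. For $t\le-1$ they are $O(\mu^{-2}t^{-2})$ in $L^2$, by Lemma \ref{wkb}(i), (ii).

\smallskip
\noindent{\it (b) The nonresonant pairs.} These are $(w_j,w_j)$, $(\bar w_j,\bar w_j)$, and the pairs with indices $j\ne l$ such that $|\omega\cdot\omega'|\ge\frac14$ on $\supp g_j\times\supp g_l$. On the corresponding spectra, the resonance function
\[
\Omega=\pm\varphi_\kappa(\xi)\pm\varphi_\kappa(\xi')-\varphi_\kappa(\xi+\xi')
\]
satisfies $|\Omega|\gtrsim\mu^3$. For equal indices this holds because $|\xi+\xi'|\ge1.9\mu_j$. For distinct indices we may assume $|\xi'|\le0.011|\xi|$. Then $\big||\xi+\xi'|-|\xi|\big|\ge|\xi'|/5$, and so $|\Omega|\gtrsim|\xi|^2|\xi'|$.

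Let $F^{\rm nr}$ be the sum of these terms. Dividing their symbols by $i\Omega$, as in the normal form method \cite{Sh}, we get $w^\flat$ with $(\partial_t-i\varphi_\kappa(D))w^\flat=F^{\rm nr}$. After a cut-off to the spectra, the new symbols are $\mu^{-2}$ times functions of $(\xi,\xi')/\mu$ which are bounded in $C_0^\infty$. Hence
\begin{equation}\label{nf}
\mu^2\|w^\flat(t)\|_{L^2}+\mu^{-1}\|F^{\rm nr}(t)\|_{L^2}\lesssim\max_j\|\bw_j(t)\|_{L^4}^2.
\end{equation}
For $1\le|I|\le3$, interpolation between $X^{0,0}$ and $X^{0,1}$ gives
\[
\|w^\flat\|_{X(I)}+\|F^{\rm nr}\|_{Y(I)}\lesssim\|w^\flat\|_{X^{0,1-\beta'}(I)}\lesssim\mu^{-2/5}\sup_{t\in I}\max_j\|\bw_j(t)\|_{L^4}^2.
\]
By \eqref{L4}, $F^{\rm nr}\to0$ in $Y([-1,2])$, and the first bound of \eqref{flat} holds. By \eqref{L4} and \eqref{nf}, we also have $\|Q(w,w^\flat)(t)\|_{L^2}\lesssim\mu^{-2}t^{-2}$ for $t\le-1$.

\smallskip
\noindent{\it (c) The remaining pairs with $j\ne l$.} By Lemma \ref{wkb}(iii), each wave is negligible outside a double cone. For these pairs the two cones have disjoint sets of directions, so their intersection is bounded. By \eqref{L4},
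\[
\big\|\langle x\rangle|\bw_j||\bw_l|\big\|_{L^2_x}\lesssim(\log\mu)^{1/2}\quad\text{on }[-1,2].
\]
The products have frequency at least $\mu$, so their contribution tends to $0$ by \eqref{dual}. For $t\le-1$, parts (ii) and (iii) of Lemma \ref{wkb} show that it is $O((\mu|t|)^{-K})$ in $L^2$ for every $K$.

\smallskip
Since $F^\flat$ is the sum of $2Q(w,w^\flat)$ and the terms (a) and (c), the lemma is proved.
\end{proof}

\subsection{The nonlinear evolution}

\begin{proof}[Proof of Theorem \ref{steer}]
{\it Choice of the waves.} Take $z_h$ and $f_h$ from Lemma \ref{control} with $\varepsilon=\theta/2$, and extend them by zero to $[-1,0]$. Let $\theta'\le\theta$ be small in terms of $\theta$ and of $M=\sup_h\|z_h\|_{X([-1,1])}$. By Lemma \ref{cone} and a partition of unity on $\mathbb B$, there are finitely many elementary forces $F^{(l)}$ and continuous functions $\chi_l:\mathbb B\to[0,1]$ such that
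\[
\Big\|if_h-\sum_l\chi_l(h)F^{(l)}\Big\|_{Y([-1,1])}\le\theta'.
\]

Form a list in which each of the corresponding triples is repeated $J$ times. If the $j$-th entry is a copy of the $l$-th triple, set $c_j=(\chi_l/J)^{1/2}$. Define $w_j$ as in Lemma \ref{stress}. The limit force $\sum_jc_j^2F_j=\sum_l\chi_lF^{(l)}$ does not depend on $J$. On the other hand, the waves $c_jw_j$ satisfy the bounds \eqref{sparse} listed after Lemma \ref{wkb} with a constant $CJ^{-1/2}$, where $C$ does not depend on $J$ or $\mu$. We fix $J$ so that this constant is at most $\theta'$.

It remains to take $\mu$ large. Property (i) follows from \eqref{limit}, because elementary forces vanish for $t\ge1$. Property (iii) follows from \eqref{L4}, the conservation of the $L^2$ norm, and Bernstein's inequality. Let us prove (ii). We write $w=w_h$.

\smallskip
\noindent{\it The interval $[-T,-1]$.} Let $\mathcal U(t,s)$ be the propagator on $\cH$ of
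\[
\zeta_t-i\varphi_\kappa(D)\zeta=2Q(w,\zeta).
\]
On $[-2\Lambda,-\Lambda]$ we rescale time by $\Lambda$, and apply Lemma \ref{small}(ii) and \eqref{lin}. Since the free group is unitary, $\|\mathcal U(t,s)\|\le1+C\theta'\le\sqrt2$ for $s\le t$ in this interval. Therefore
\begin{equation}\label{prop}
\|\mathcal U(t,s)\|\le2(s/t)^{1/2},\qquad s\le t\le-1.
\end{equation}

The function $\zeta=u-w-w^\flat$ solves
\[
\zeta_t-i\varphi_\kappa(D)\zeta=2Q(w,\zeta)+Q(w^\flat+\zeta,w^\flat+\zeta)+F^\flat,
\]
with $\|\zeta(-T)\|\lesssim\mu^{-2/5}/T$. We claim that, for $\mu$ large independently of $T$ and $h$,
\begin{equation}\label{ind}
\|\zeta(-n)\|\le\mu^{-1/4}/n,\qquad n=T,T-1,\dots,1.
\end{equation}
Suppose that this holds for all $l$ with $n<l\le T$. By \eqref{flat}, Lemma \ref{small}(i) and the contraction principle, $\zeta$ exists on $[-l,1-l]$ and its $X$ norm there is $O(\mu^{-1/4}/l)$. Hence
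\[
\zeta(1-l)=\mathcal U(1-l,-l)\zeta(-l)+O(\mu^{-1/2}l^{-2})\quad\text{in }\cH.
\]
Iterating this identity and using \eqref{prop}, we get
\[
\|\zeta(-n)\|\lesssim\Big(\frac Tn\Big)^{1/2}\frac{\mu^{-2/5}}T+\sum_{l>n}\Big(\frac ln\Big)^{1/2}\frac{\mu^{-1/2}}{l^2}\lesssim\frac{\mu^{-2/5}}n.
\]
This proves \eqref{ind}. In particular $\|u(-1)-w(-1)\|\lesssim\mu^{-1/4}$.

\smallskip
\noindent{\it The interval $[-1,1]$.} The function $z=u-w$ solves \eqref{pert} with $\mathcal L=2Q(w,\cdot)$ and $F=Q(w,w)$. We compare it with $z_h$ by Lemma \ref{stab}. By Lemma \ref{small}(i), \eqref{limit} and the previous step, $\varepsilon\le C\theta'$ for large $\mu$. So $z$ exists on $[-1,1]$, and $\|z(1)-z_h(1)\|\le C_M\theta'\le\theta/2$.
\end{proof}

\section{The blow-up}

Write $\bv_*=\bR\psi_*$ and $U=\eta_*+i\psi_*$. We know that $U\in H^1$ and $Q(U,U)\in L^2$. Hence
\[
u_*(t,x)=(1-3t)^{-2/3}\,U\big((1-3t)^{-1/3}x\big)
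\]
belongs to $X([0,\tau])$ for each $\tau<\frac13$. It is the solution of \eqref{eq} with $\kappa=0$ and datum $U$.

\subsection{Renormalization}

Let $\cS f=\frac14f(\cdot/2)$. Since $\widehat{\cS f}(\xi)=\widehat f(2\xi)$,
\begin{equation}\label{S}
\|\cS\|_{H^s\to H^s}\le2^{\sigma-1}<0.6\quad\text{for all }s\ge-\sigma.
\end{equation}
Let $\mathcal R$ be the flow of \eqref{eq} with $\kappa=0$ during the time $\frac7{24}$, followed by $\cS$. This map is smooth near $U$ in $\cH$, and $\mathcal R(U)=U$. By scaling, for each integer $\nu\ge1$, the iterate $\mathcal R^\nu$ is the flow during the time $\tau=(1-8^{-\nu})/3$, followed by $\cS^\nu$. We write
\[
\mathcal R^\nu=\mathcal O\,\mathcal G,\qquad\mathcal O=\cS^\nu e^{i\tau\varphi_0(D)}.
\]
By Duhamel's formula and Proposition \ref{bil}, $d\mathcal G(U)=1+\mathcal K$ with $\mathcal K$ compact.

In particular $\mathcal A=d\mathcal R(U)$ is a compact perturbation of an operator of norm less than $0.6$. By the analytic Fredholm theorem, the part of its spectrum of modulus greater than $0.6$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(\max(0.6,4^{-c_0}),1)$ which is not the modulus of a point of the spectrum. The parts of the spectrum inside and outside the circle of radius $\varrho$ give a real invariant splitting
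\[
\cH=\cH_s\oplus\cH_u,\qquad\dim\cH_u<\infty,
\]
with projections $\Pi_s$ and $\Pi_u$. Set $\|f\|_*=\max(\|\Pi_sf\|,\|\Pi_uf\|)$ and $\mathsf q=\varrho^\nu$. By the spectral radius formula, for large $\nu$,
\begin{equation}\label{hyp}
\|\mathcal A^\nu|_{\cH_s}\|\le\frac{\mathsf q}4,\qquad\|(\mathcal A|_{\cH_u})^{-\nu}\|\le\frac1{4\mathsf q}.
\end{equation}

Now let $\kappa>0$, and let $w$ be a free wave that satisfies Theorem \ref{steer}(i). Put $t_n=\frac43-\frac138^{-\nu n}$, so that $t_0=1$. For any function $v(t,x)$, let
\[
v^{(n)}(t)=\cS^{\nu n}v(t_n+8^{-\nu n}t),\qquad0\le t\le\tau.
\]
The function $u=w+z$ solves \eqref{eq} on $[t_n,t_{n+1}]$ exactly when $z^{(n)}$ solves \eqref{pert} on $[0,\tau]$ with
\[
\kappa_n=4^{-\nu n}\kappa,\qquad\mathcal L_n=2Q(w^{(n)},\cdot),\qquad F_n=8^{-\nu n}Q(w,w)^{(n)}.
\]
We denote by $\mathcal R_n$ the map $z^{(n)}(0)\mapsto z^{(n+1)}(0)=\cS^\nu z^{(n)}(\tau)$.

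\begin{lemma}\label{renorm}
One can choose $\nu$, then $r_0>0$, and then $\kappa,\theta>0$, independently of $w$, so that \eqref{hyp} holds and the following is true. For all $n\ge0$ and $\|f\|_*\le r_0\mathsf q^n$,
\begin{equation}\label{E}
\mathcal R_n(U+f)=U+\mathcal A^\nu f+E_n(f),\qquad\|E_n(f)\|_*\le\tfrac18r_0\mathsf q^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
The dilation $\cS$ halves the frequencies, and it multiplies the constant in \eqref{sparse} by $2^{3\gamma-3}\le\frac12$. So $w^{(n)}$ is $2^{-\nu n}\theta$-sparse. The change of time variable multiplies the $H^{-\beta'}_t$ norm by at most $8^{\nu n(1/2+\beta')}\le8^{\nu n}$. By \eqref{S}, $\|F_n\|_{Y([0,\tau])}\le0.6^{\nu n}\theta$. With Lemma \ref{small} and the choice of $\varrho$, we get
\[
\varepsilon_n:=\kappa_n^{c_0}+\|\mathcal L_n\|_{X\to Y}+\|F_n\|_Y\lesssim(\kappa^{c_0}+\theta)\mathsf q^n.
\]

Let $\mathcal O_n=\cS^\nu e^{i\tau\varphi_{\kappa_n}(D)}$. By Lemma \ref{stab}, $\mathcal R_n(U+f)=\mathcal O_n\mathcal G(U+f)+O_\nu(\varepsilon_n)$. Thus
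\[
E_n(f)=(\mathcal O_n-\mathcal O)\big(\mathcal G(U)+f+\mathcal Kf\big)+O_\nu(\|f\|^2+\varepsilon_n).
\]
We have $\|\mathcal O_n-\mathcal O\|\le2\cdot0.6^\nu$. Since $\mathcal G(U)\in H^1$, we have $(\mathcal O_n-\mathcal O)\mathcal G(U)=O_\nu(\kappa_n)$. Since $\mathcal K$ is compact, $\|(\mathcal O_n-\mathcal O)\mathcal K\|\le0.6^\nu$ for all $n$ if $\kappa$ is small. Hence
\[
\|E_n(f)\|_*\le\big(C\,0.6^\nu r_0+C_\nu r_0^2+C_\nu(\kappa^{c_0}+\theta)\big)\mathsf q^n,
\]
where $C$ does not depend on $\nu$. As $\varrho>0.6$, the choices can be made in the stated order.
\end{proof}

\subsection{Proof of the main results}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{main}]
Fix the constants of Lemma \ref{renorm}. Apply Theorem \ref{steer} to the ball $\mathbb B=\{U+g:\ g\in\cH_u,\ \|g\|\le r_0\}$, and let $T\ge1$ be any integer. For $h=U+g$, the solution with $u(-T)=w_h(-T)$ satisfies
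\begin{equation}\label{e}
u(1)-w_h(1)=U+g+e(g),\qquad\|e(g)\|_*\le r_0/4,
\end{equation}
provided that $\theta$ was taken small enough. The map $e$ is continuous. Each map $E_n$ now depends continuously on $g$ through $w_h$.

\smallskip
\noindent{\it Choice of the parameter.} Let $\Sigma$ be the set of sequences $(g,g_0,g_1,\dots)$ in $\cH_u$ with $\|g\|\le r_0$ and $\|g_n\|\le r_0\mathsf q^n$. It is convex, and compact in the product topology. Given a point of $\Sigma$, define $f_n\in\cH$ recursively by $\Pi_uf_n=g_n$ and
\[
\Pi_sf_0=\Pi_se(g),\qquad\Pi_sf_{n+1}=\Pi_s\big(\mathcal A^\nu f_n+E_n(f_n)\big).
\]
By \eqref{hyp} and \eqref{E}, $\|f_n\|_*\le r_0\mathsf q^n$ for all $n$. Set
\[
g_n'=(\mathcal A|_{\cH_u})^{-\nu}\big(g_{n+1}-\Pi_uE_n(f_n)\big),\qquad g'=g_0'-\Pi_ue(g).
\]
Then $\|g_n'\|\le\frac12r_0\mathsf q^n$ and $\|g'\|\le r_0$. These bounds would still hold if the bounds on $E_n$ and $e$ were doubled.

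We have defined a continuous map of $\Sigma$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. At this point,
\[
f_0=g+e(g),\qquad U+f_{n+1}=\mathcal R_n(U+f_n).
\]
So the solution $u=w_h+z$ exists on $[-T,\frac43)$, and $z^{(n)}(0)=U+f_n\to U$ in $\cH$. It takes values in $H^\infty$, as its datum does.

\smallskip
\noindent{\it Convergence to the profile.} By \eqref{S}, $w_h^{(n)}\to0$ in $X([0,\tau])$. By Lemma \ref{stab}, the sequence $u^{(n)}$ is therefore bounded in $X([0,\tau])$, and converges to $u_*$ in $C([0,\tau];\cH)$. Each $u^{(n)}$ solves \eqref{eq} with $\kappa_n$. If the sequence is bounded in $X^{s,\beta}([0,\tau])$ for some $s\ge-\sigma$, then \eqref{smooth} and \eqref{S} give
\[
\|u^{(n+1)}(0)\|_{H^{s+1/20}}\le0.6\,\|u^{(n)}(0)\|_{H^{s+1/20}}+C.
\]
So it is also bounded in $X^{s+1/20,\beta}([0,\tau])$. By induction and interpolation, $u^{(n)}\to u_*$ in $C([0,\tau];H^s)$ for every $s$. This shows that $U\in H^\infty$, which completes the proof of Theorem \ref{profiles}. It also shows that
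\[
\ell^2u(t,\ell\,\cdot)\to U\quad\text{in every }H^s\text{ as }t\to\tfrac43,\qquad\ell=(4-3t)^{1/3}.
\]

\smallskip
\noindent{\it Return to \eqref{KdV}.} We apply \eqref{scale}, where $\lambda\sim\epsilon^{-1/2}$ because $\kappa$ is fixed. The resulting solution satisfies \eqref{conv} with $T^*=\kappa(T+\frac43)/\lambda$. By Theorem \ref{steer}(iii), its Schwartz datum satisfies
\[
\|(\eta_0,\bv_0)\|_{W^{k,p}}\le C\lambda^{k+1}(\lambda/T)^{1-2/p}.
\]
We choose the least integer $T$ for which the right-hand side is at most $\delta$. This gives the stated bound on $T^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
By scaling we work with \eqref{eq} and the value of $\kappa$ fixed above. Let $u_0$ be the datum. If its lifespan is finite there is nothing to prove. Otherwise fix $T$, let $v$ be the solution on $[-T,\infty)$ with $v(-T)=u_0$, and let $v_y(t,x)=v(t,x-y)$. We repeat the preceding proof for the data $v_y(-T)+w_h(-T)$, writing now $u=v_y+w_h+z$. The equation for $z$ acquires the term $2Q(v_y,w_h+z)$. It suffices to check that, for large $|y|$, the bounds on $E_n(f_n)$ and $e(g)$ are at most doubled.

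By \eqref{S} and the local theory, $v_y^{(n)}$ and $w_h^{(n)}$ are $O(0.6^{\nu n})=o(\mathsf q^n)$ in $X([0,\tau])$, uniformly in $y$ and $h$. So the new term adds only $o(\mathsf q^n)$ to $\varepsilon_n$. This settles the steps $n\ge n_0$, where $n_0$ does not depend on $y$.

On $[-T,1]$ and in the first $n_0$ steps, the solutions of \eqref{eq} used in the preceding proof form compact families in $X$, indexed by $\Sigma$. The functions $v_y$ are bounded in $X$ and tend weakly to $0$ as $|y|\to\infty$. By the compactness in Proposition \ref{bil}, $Q(v_y,\cdot)\to0$ in $Y$, uniformly on these families. Thus adding $v_y$ to any of these solutions gives a solution of \eqref{eq} up to an error $o(1)$. We apply Lemma \ref{stab} finitely many times. It shows that the new quantities $e(g)$, $f_n$ and $E_n(f_n)$, for $n<n_0$, are well defined and continuous on $\Sigma$, and converge uniformly to the old ones.

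So for some $y$ and $h$ the solution blows up at $t=\frac43$. By translation invariance, the datum $u_0+w_h(-T,\cdot+y)$ has a finite lifespan. We let $T\to\infty$ and use Theorem \ref{steer}(iii).
\end{proof}

\section{Final comments}

The case $p=2$ is not covered by Theorems \ref{main} and \ref{dense}. Our waves have a small amplitude because they are spread over a large region, and their $L^2$ norm does not decrease in this process. We do not know whether data that are small in $H^s$, for large $s$, can blow up. We have not determined the spectrum of $\mathcal A$ either, so we do not know whether one of the collapses is stable.

Although their derivatives are small, our data oscillate at wavelengths shorter than the depth. At such wavelengths \eqref{KdV} no longer approximates the Euler equations. The results are therefore statements about the model. They show that no bound on the amplitude and on finitely many derivatives of the data guarantees that its solutions remain smooth.

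\end{document}
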